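\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{algorithm}{Algorithm}

\def\supp{\mathop{\rm supp}\nolimits}
\def\hess{\mathop{\rm Hess}\nolimits}
\def\grad{\mathop{\rm grad}\nolimits}
\def\nor{\mathop{\rm nor}\nolimits}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Estimation of the Riemannian Median at the Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which computes the median of a probability measure on a Riemannian manifold to accuracy $\eps$ from $O(\log(1/\eps))$ values and subgradients of the mean distance function. The constant depends only on curvature bounds and radii. It does not depend on the dimension or on the measure, which may have atoms or lie on a geodesic. For $N$ points of $\R^n$ the running time is $O(Nn\log(1/\eps))$, which improves the bound $O(Nn\log^3(1/\eps))$ of Cohen, Lee, Miller, Pachocki and Sidford. We also prove that the order $\log(1/\eps)$ is optimal, and that our restriction on the support in positive curvature is sharp: on the sphere $\mathbb{S}^3$, any radius larger than $\pi/4$ forces a number of evaluations of order at least $\eps^{-1/4}$.
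\end{abstract}

\maketitle

\section{introduction}

A median of a probability measure $\mu$ on a Riemannian manifold is a minimum point of
\[f(x)=\int d(x,p)\,\mu(dp).\]
It was proposed as a robust center for manifold-valued data by Fletcher et al.\ \cite{Fletcher}, and its uniqueness was studied by Yang \cite{Yang} and Afsari \cite{Afsari}. Two things make it hard to compute. The function $f$ is not smooth where $\mu$ concentrates, and it is almost flat in one direction when $\mu$ is close to a geodesic.

Yang \cite{Yang} proved that a subgradient algorithm converges whatever the sign of the curvature. If $\mu$ is not carried by a geodesic, the squared distance to the median after $k$ steps is $O(1/k)$ for suitable stepsizes, with a constant that depends on $\mu$. The rates later obtained for stochastic, general subgradient and horospherical methods \cite{ADPY,ZhangSra,CK} are also sublinear. So are the bounds of Beck and Sabach \cite{Beck} for Weiszfeld's algorithm \cite{Weiszfeld}. For general Lipschitz convex functions on hyperbolic space, any bound that is free of the dimension must be of order at least $\eps^{-2}$, see Wu et al.\ \cite{Wu} and Criscitiello \cite{Cris}.

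The known bounds that are polylogarithmic in $1/\eps$ concern special spaces. Hirai, Nieuwboer and Walter \cite{HNW} compute the median of finitely many points of hyperbolic space by an interior point method, whose number of Newton steps grows with the number of points. Ellipsoid methods are available in constant curvature \cite{CMB} and, by recent work of Hu and Simchi-Levi \cite{Hu}, on locally symmetric manifolds. Their number of steps grows with the dimension. For $N$ points of $\R^n$, the best bound we know is the time $O(Nn\log^3(1/\eps))$ of the randomized algorithm of Cohen et al.\ \cite{Cohen}.

Our purpose is to obtain the optimal order in $\eps$ on general manifolds and for all measures. For a measure supported in a ball of radius $\sigma$, we find a point at which $f$ is within $\eps\sigma$ of its minimum after
\[O\big(\Lambda\log(2\Lambda)\,(Z\log(2Z)+\log(1/\eps))\big)\]
evaluations of $f$ and of the subgradient used in \cite{Yang} (Theorem \ref{main}). The implied constant is absolute. The numbers $1\le\Lambda\le Z$ are defined below. They measure the pinching of the curvature and the size of the ball, and $\Lambda=1$ if the curvature is nonnegative or constant. On a Hadamard manifold with bounded curvature, a finite first moment can replace the bounded support. In the last section we show that neither the order $\log(1/\eps)$ nor the range of radii can be improved. We do not know the best dependence on $Z$ and $\Lambda$. Our absolute constants are very large, and we make no claim of practical efficiency.

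The starting point is an observation of Cohen et al.\ \cite{Cohen}: the Hessian of a smoothed Euclidean cost has at most one small eigenvalue. We prove a Riemannian form of this fact which involves only values of $f$. Instead of computing an eigenvector, we keep a chord along which $f$ is nearly constant, and descend from a bounded number of points on its prolongation. This is the idea of the ravine method of Gelfand and Tsetlin \cite{GT}. The descents use Polyak's steps \cite{Polyak}, which Davis et al.\ \cite{Davis} have combined with ravines in a smooth local setting. Near atoms we use the classical perceptron argument \cite{Novikoff}.

In what follows, $M$ is a complete Riemannian manifold and $d_p=d(\cdot,p)$. The open ball $B(a,\rho)$, $0<\rho\le\infty$, is convex: any two of its points $x,y$ are joined by a unique shortest geodesic $[x,y]$, and this geodesic stays in the ball. The sectional curvatures in the ball lie between two real numbers $\delta\le\Delta$. We fix $0<\sigma<\rho$, put $\B=\bar B(a,\sigma)$, and assume one of the following.
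\begin{itemize}
\item[(A)] $\supp\mu\subset\B$. If $\Delta>0$, then $\sigma\le\pi/(4\sqrt\Delta)$ and $\rho\le\pi/(2\sqrt\Delta)$.
\item[(B)] $\rho=\infty$, $\Delta\le0$ and $f(a)\le\sigma/2$.
\end{itemize}
The setting of \cite{Yang} is contained in (A). In both cases $f(a)\le\sigma$.

\begin{notation}
Put $\kappa=\sqrt{\max(-\delta,0)}$, $\kappa_0=\sqrt{\max(-\Delta,0)}$ and
\[Z=\max\Big\{1,\kappa\sigma,\frac{\sigma}{\rho-\sigma}\Big\},\quad
\Lambda=\max\Big\{1,\frac{\kappa\sigma}{1+\kappa_0\sigma}\Big\},\quad
\lambda=\frac\sigma Z,\quad \lambda_0=\frac{\lambda}{100}.\]
Thus $\lambda\le\min\{\sigma,\rho-\sigma\}$ and $\kappa_0\lambda\le\kappa\lambda\le1$. The letter $C$ denotes positive constants, which are absolute except in the last section.
\end{notation}

\begin{notation}
Put $f_*=\min_\B f$ and
\[H(x)=\int_{M\setminus\{x\}}\grad d_p(x)\,\mu(dp).\]
A \emph{query} at $x$ returns $f(x)$ and $H(x)$. For $y\in\B$ and $R>0$ let $Q=Q(y,R)=\B\cap\bar B(y,R)$. We write $\Pi$ for the radial retraction of $B(a,\rho)$ onto $\B$, and $\Pi_Q$ for $\Pi$ followed by the radial retraction onto $\bar B(y,R)$.
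\end{notation}

The first lemma collects the standard facts that we need.

\begin{lemma}\label{comparison}
i) Let $x\ne p$ be in $B(a,\rho)$, let $d=d(x,p)$, and let $v^{\nor}$ be the component of $v\in T_xM$ orthogonal to $\grad d_p$. Then
\[\hess d_p(v,v)\le(1/d+\kappa)|v^{\nor}|^2.\]
If $d\le1.6\,\sigma$, then $\hess d_p(v,v)\ge\frac13(1/d+\kappa_0)|v^{\nor}|^2$.

ii) The sets $\B$ and $Q(y,R)$ are convex, and $d_p$ is convex on $\B$ for $p\in\B\cup\supp\mu$. The function $f$ is convex on $\B$, and
\begin{equation}\label{subgrad}
f(u)\ge f(x)+\langle H(x),\exp_x^{-1}u\rangle\qquad(x,u\in\B).
\end{equation}

iii) For $x\in\B$, $p\in B(a,\rho)$, $d=d(x,p)$ and $|v|,|v'|<\lambda$,
\begin{gather}
d(\exp_xv,p)^2\le d^2-2\langle v,\exp_x^{-1}p\rangle+\big(1+\kappa(d+|v|)\big)|v|^2,\label{cosine}\\
d(\exp_xv,\exp_xv')\le2|v-v'|.\label{rauch}
\end{gather}

iv) The map $\Pi$ does not increase the distance to any point of $\B$, and $f\circ\Pi\le f$. The map $\Pi_Q$ takes its values in $Q$ and does not increase the distance to any point of $Q$.
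\end{lemma}

\begin{proof}
Shortest geodesics in $B(a,\rho)$ are unique and, by the bound on $\rho$, free of conjugate points. So no point of the ball is in the cut locus of another, every geodesic in the ball is minimizing, and the Hessian and Rauch comparison theorems apply.

Part i) follows from Hessian comparison, from $\max\{1,t\}\le t\coth t\le1+t$, and from $t\cot t>1/3$ for $0<t\le0.4\pi$. Hessian comparison also shows that $d_a$ is convex on $B(a,\rho)$, and that $d_p$ is convex on $\B$ for the stated points $p$. Integration gives ii). By i), $\hess\frac12d_p^2\le1+\kappa d_p$, and Taylor's formula gives \eqref{cosine}. Rauch's theorem gives $\|d(\exp_x)_v\|\le\sinh1<2$, whence \eqref{rauch}.

If $u\in\B$ and $x\notin\B$, the convexity of $d_a$ gives $\langle\grad d_a(x),\exp_x^{-1}u\rangle\le0$. So $d_u$ does not increase while $x$ moves radially to $\Pi x$. The same argument applies to the retraction towards $y$ inside $\B$. In case (A) it follows that $f\circ\Pi\le f$. In case (B), for $x\notin\B$ we have $f(\Pi x)\ge\sigma-f(a)\ge f(a)$, and $f$ is convex on $[a,x]$, so $f(x)\ge f(\Pi x)$.
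\end{proof}

By iv), $f_*$ is the minimum of $f$ on the whole of $B(a,\rho)$.

\section{shape of the mean distance function}

We bound the convexity of $f$ from above in all directions, and from below in all directions but one. The two bounds are expressed by the closely related quantities
\[\omega(x,r)=\int\frac{r^2}{d(x,p)+r}\,\mu(dp),\qquad W(x,r)=\kappa_0+\int\frac{\mu(dp)}{d(x,p)+r}.\]
Note that $\omega(x,r)$ increases with $r$. If $f(x)\le1.1\,\sigma$ and $r\le\sigma/10$, Jensen's inequality gives $W(x,r)\ge(1+\kappa_0\sigma)/(2\sigma)$, and so
\begin{equation}\label{Wlow}
W(x,r)\ge\frac1{2\sigma},\qquad \kappa\le2\Lambda W(x,r).
\end{equation}

\begin{lemma}\label{upper}
Let $x\in\B$ and $0<r<\lambda$. For $|v|\le r$,
\begin{equation}\label{taylor}
f(\exp_xv)\le f(x)+\langle H(x),v\rangle+4\omega(x,r)+\kappa r^2.
\end{equation}
If $f\ge f(x)-h$ on $Q(x,r)$, then
\begin{equation}\label{gradient}
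r|H(x)|\le h+4\omega(x,r)+\kappa r^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=d(x,p)$ and consider $d_p(\exp_xv)-d-\langle\grad d_p(x),v\rangle$, omitting the last term if $p=x$. If $d\le r$, this is at most $2r\le4r^2/(d+r)$. If $d>r$, then by \eqref{cosine} and $\sqrt{d^2+t}\le d+t/(2d)$ it is at most
\[\frac{r^2}{2d}\big(1+\kappa(d+r)\big)\le\frac{r^2}{d+r}+\kappa r^2.\]
Integration gives \eqref{taylor}. For \eqref{gradient} take $v=-rH(x)/|H(x)|$. By Lemma \ref{comparison}\,iv), $\Pi\exp_xv\in Q(x,r)$, and $f(\exp_xv)\ge f(\Pi\exp_xv)\ge f(x)-h$.
\end{proof}

\begin{lemma}\label{thin}
Let $0<r\le\lambda/10$. Let $\gamma_1:[-r,r]\to\B$ be a unit speed geodesic on which $f$ varies by at most $h$, and let $o=\gamma_1(0)$.

i) We have $\mu(\bar B(o,r/2))\le2h/r$.

ii) Suppose that $f(o)\le1.1\,\sigma$. Let $\gamma_2:[0,r]\to\B$ be a unit speed geodesic from $o$ on which $f$ varies by at most $h$. Let $\theta\in[0,\pi/2]$ be the angle between the lines $\R\dot\gamma_1(0)$ and $\R\dot\gamma_2(0)$. Then, for an absolute constant $C_1\ge1$,
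\[\theta^2r^2\,W(o,r)\le C_1h.\]
\end{lemma}

\begin{proof}
i) The second difference $d_p(\gamma_1(r))+d_p(\gamma_1(-r))-2d_p(o)$ is nonnegative on $\supp\mu$, and it is at least $r$ if $d(o,p)\le r/2$. Its integral is at most $2h$.

ii) Write $d=d(o,p)$ and suppose that $r/2<d\le1.5\,\sigma$. The line spanned by $\grad d_p(o)$ makes an angle at least $\theta/2$ with one of the two lines, say $\R\dot\gamma_i(0)$. For $0\le t\le r/4$ put $\psi(t)=d_p(\gamma_i(t))$ and $q=1-\psi'^2$. Then
\[q(0)\ge\theta^2/\pi^2,\qquad r/4\le\psi\le\min\{3d/2,\,1.6\,\sigma\}.\]
By Lemma \ref{comparison}\,i), $0\le\psi''\le(4/r+\kappa)q$, so $q'\ge-2(4/r+\kappa)q$. As $\kappa r\le1/10$, this gives $q(t)\ge e^{-2.05}q(0)\ge q(0)/8$. The lower bound for the Hessian now yields $\psi''\ge(1/d+\kappa_0)\theta^2/(36\pi^2)$. Therefore
\[\sum_{i=1,2}\Big(d_p(o)+d_p(\gamma_i(r/4))-2d_p(\gamma_i(r/8))\Big)\ge\frac{\theta^2r^2}{C}\Big(\frac1d+\kappa_0\Big).\]
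The left side is nonnegative on $\supp\mu$ and its integral is at most $4h$. On $\{d\le r/2\}$ we use i) and $\kappa_0\le1/r$. Together these give
\[\theta^2r^2\int_{\{d\le1.5\sigma\}}\Big(\kappa_0+\frac1{d+r}\Big)\mu(dp)\le Ch.\]
By Markov's inequality, $\mu\{d\le1.5\,\sigma\}\ge1/4$. The integrand decreases with $d$, so the last integral is at least $W(o,r)/4$.
\end{proof}

As a first consequence, low sublevel sets are close to geodesic segments.

\begin{proposition}\label{packing}
There is an absolute constant $c_0>0$ such that the set
\[S=\{x\in\B:f(x)\le f_*+c_0\sigma/Z^2\}\]
contains at most $1+200Z$ points with mutual distances larger than $2\lambda_0$.
\end{proposition}

\begin{proof}
Let $r=\lambda_0/4$. The set $S$ is compact and convex. Choose $q_1,q_2\in S$ at maximal distance. We may assume that $d(q_1,q_2)>2r$. Let $I$ be obtained from $[q_1,q_2]$ by removing a piece of length $r$ at each end. We claim that every $w\in S$ is within $2r$ of $I$.

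Let $o$ be a point of $I$ nearest to $w$, and suppose that $d(o,w)>2r$. Apply Lemma \ref{thin}\,ii) to $[q_1,q_2]$ and $[o,w]$, with $h=c_0\lambda^2/\sigma$. By \eqref{Wlow}, their angle satisfies $\theta\le1$ if $c_0$ is small enough. By the first variation formula, $o$ must be an end of $I$, say the one near $q_1$, and $\exp_o^{-1}w$ makes the angle $\theta$ with $\grad d_{q_2}(o)$. The convexity of $d_{q_2}$ then gives
\[d(w,q_2)\ge d(o,q_2)+d(o,w)\cos\theta>d(o,q_2)+r=d(q_1,q_2),\]
a contradiction.

So points of $S$ more than $2\lambda_0$ apart have nearest points on $I$ more than $\lambda_0$ apart. The length of $I$ is at most $2\sigma=200Z\lambda_0$.
\end{proof}

\section{searching along a chord}

\begin{definition}
A \emph{chord} is a triple $(y,z,s)$ with $y,z\in\B$ and $s>0$, such that $\ell=d(y,z)\in(0,\lambda_0]$, $f(y)\le\sigma$, and
\[f(z)\le f(y)+s\ell,\qquad f\ge f(y)-s\ell\quad\text{on }Q(y,\ell).\]
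We call $y$ its \emph{anchor}, $\ell$ its \emph{length} and $s$ its \emph{slope}. In this section we write $h=s\ell$.
\end{definition}

By convexity, every chord satisfies
\begin{equation}\label{slope}
f(x)\ge f(y)-s\max\{\ell,d(x,y)\}\quad(x\in\B),\qquad f(y)-f_*\le2\sigma s.
\end{equation}

If a query at $x\in\B$ returns $H(x)=0$, then $x$ is a median and we stop. We assume from now on that this does not happen. For $Q=Q(y,R)$ with $R\le4\ell$, for $x\in Q$ and for $0<t\le\ell$, put
\[g(x)=H(x)/|H(x)|,\qquad\Phi_Q(x,t)=\Pi_Q\exp_x(-tg(x)).\]
From \eqref{cosine}, Lemma \ref{comparison}\,iv) and $9\kappa\ell\le1$ we get a local form of the fundamental inequality of \cite{Yang}:
\begin{equation}\label{fejer}
d(\Phi_Q(x,t),u)^2\le d(x,u)^2+2t\langle g(x),\exp_x^{-1}u\rangle+2t^2\qquad(u\in Q).
\end{equation}

The first procedure depends on a number $\eta\le1/4$, which is a power of $1/2$, and on a constant $C_3$. We put $\xi=\eta/64$.

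\begin{algorithm}\label{search}
\emph{Search} on a chord $(y,z,s)$ with radius $R\in\{2\ell,4\ell\}$.

Let $Q=Q(y,R)$. Let $o_1,o_2$ be the points that trisect $[y,z]$, and let $e_i$ be a unit tangent vector to $[y,z]$ at $o_i$. For $i\in\{1,2\}$ and all integers $|j|\le5/\xi$ and $|k|\le4/\xi$, perform the following run.

\noindent\textbf{Step 1:} Put $x=\Pi_Q\exp_{o_i}(j\xi\ell e_i)$ and $L=f(y)+k\xi h$.

\noindent\textbf{Step 2:} While $f(x)>L$, and at most $\lceil C_3\Lambda\rceil$ times, replace $x$ by
\[\Phi_Q(x,t),\qquad t=\min\Big\{\ell,\frac{f(x)-L}{2|H(x)|}\Big\}.\]

All the points visited, together with $y$, are queried and form the output $X\subset Q$. The \emph{best point} of the search is a point of $X$ where $f$ is least.
\end{algorithm}

\begin{proposition}\label{searchprop}
There is an absolute constant $C_2\ge1$ such that the following holds for every $\eta$, if $C_3$ is large enough in terms of $\eta$ alone. For each $w\in Q$ with $f(w)\le f(y)$ there is $x\in X$ such that $f(x)\le f(w)+\eta h$ and
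\[d(x,w)\le\ell\qquad\text{or}\qquad\ell\,W(y,\ell)\le C_2s.\]
In particular, the best point minimizes $f$ on $Q$ up to $\eta h$.
\end{proposition}

\begin{proof}
Since $d(o_1,o_2)=\ell/3$, one of these two points, say $o=o_i$, satisfies $\ell/6\le d(o,w)\le5\ell$. On $[y,z]$ and on $[o,w]$ the values of $f$ lie between $f(y)-4h$ and $f(y)+h$. Let $\theta\in[0,\pi/2]$ be the angle between the tangent lines of these geodesics at $o$, and put $b=10\theta\ell\le16\ell$ and $W=W(o,\ell/6)$. Lemma \ref{thin}\,ii), with $r=\ell/6$, gives
\begin{equation}\label{bW}
b^2W\le Ch.
\end{equation}

\emph{Choice of a run.} Let $u\in[o,w]$ be such that $d(o,u)$ is a multiple of $\xi\ell$ and $\xi\ell\le d(u,w)\le2\xi\ell$. Then $d(o,u)\ge\xi\ell$, and by convexity
\[f(u)\le f(w)+12\xi\cdot5h=f(w)+60\xi h.\]
By \eqref{rauch} and Lemma \ref{comparison}\,iv), one of the starting points with $|j|\xi\ell=d(o,u)$ is within $2\theta\,d(o,u)\le b$ of $u$. Consider the run from this point with a level $L\in[f(u),f(u)+\xi h]$ such that $L\le f(y)+h$. At each step, \eqref{subgrad} gives $\langle g(x),\exp_x^{-1}u\rangle\le-2t$. So by \eqref{fejer} the step decreases $d(x,u)^2$ by at least $2t^2$. In particular the run stays within $b$ of $u$. We show that it reaches a point with $f(x)\le L+\xi h$. This is clear if $b=0$, so let $b>0$.

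\emph{Length of the steps.} Lemma \ref{thin}\,i), applied to $[o,w]$ at $u$ with $r=\xi\ell$, gives $\mu(\bar B(u,\xi\ell/2))\le10h/(\xi\ell)$. For $p$ outside this ball,
\[d(o,p)+\ell/6\le12\,d(u,p)/\xi.\]
Hence, by \eqref{bW},
\[\omega(u,b)\le\frac{10bh}{\xi\ell}+\frac{12b^2W}{\xi}\le\frac{Ch}\xi.\]
Let $x$ be a point of the run and put $r=b/\sqrt\Lambda$. Since $d(x,u)\le b$, we have $\omega(x,r)\le\omega(x,b)\le2\omega(u,b)$. By \eqref{Wlow} and \eqref{bW}, $\kappa r^2\le2b^2W\le Ch$. On $Q(x,r)\subset Q(y,20\ell)$ we have $f\ge L-21h$ by \eqref{slope}. So \eqref{gradient} gives
\[r|H(x)|\le f(x)-L+Ch/\xi.\]
If $f(x)>L+\xi h$, the right side is at most $C\xi^{-2}(f(x)-L)$, and so $t\ge\xi^2b/(C\sqrt\Lambda)$. There are at most $C\xi^{-4}\Lambda$ such steps, because $d(x,u)^2\le b^2$ at the start.

\emph{Conclusion.} If $C_3$ is large enough, the run contains a point $x$ with
\[f(x)\le L+\xi h\le f(w)+62\xi h,\qquad d(x,w)\le10\theta\ell+2\xi\ell.\]
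If $\theta\le1/20$, then $d(x,w)\le\ell$. Otherwise $b\ge\ell/2$, and \eqref{bW} gives $\ell W\le C_2s$ with $C_2$ independent of $\eta$. Finally $W(y,\ell)\le W$, because $d(o,p)+\ell/6\le d(y,p)+\ell$.
\end{proof}

We can now fix all the constants. Let $\beta$ be a power of $1/2$ with $\beta\le2^{-14}/C_2$. Put
\[\tau=2^{-10}\beta^2,\qquad\eta=\tau/64,\]
and take $C_3$ from Proposition \ref{searchprop}. A search then makes $O(\Lambda)$ queries.

The second alternative in Proposition \ref{searchprop} can occur when the anchor is close to an atom, and then shortening the chord need not reduce its slope. The next procedure finds a better direction in this case.

\begin{algorithm}\label{probe}
\emph{Probe} on a chord $(y,z,s)$.

Let $Q=Q(y,4\ell)$, and let $x_0\in[y,z]$ be at distance $\tau\ell$ from $y$. Put $x_{k+1}=\Phi_Q(x_k,\beta\ell/16)$ for $0\le k<1/\tau$. All the points $x_k$ are queried and form the output.
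\end{algorithm}

\begin{proposition}\label{probeprop}
Suppose that
\[f\ge f(y)-\beta^2h\ \text{ on }Q(y,4\ell),\qquad\ell\,W(y,\ell)\le C_2s,\qquad\kappa\ell\le s.\]
Suppose also that $f(w)\le f(y)$ for some $w\in\B$ with $d(y,w)=2\ell$. Then some point $x$ of the probe satisfies
\[d(x,y)\ge\tau\ell,\qquad f(x)\le f(y)+\frac s{32}\,d(x,y).\]
\end{proposition}

\begin{proof}
Let $o$ be the midpoint of $[y,w]$ and put $r=\beta\ell$. We first show that $f$ is nearly constant on $\bar B(o,r)$. It varies by at most $\beta^2h$ on $[y,w]$, so $\mu(\bar B(o,\ell/2))\le2\beta^2s$ by Lemma \ref{thin}\,i). For $p$ outside this ball, $d(y,p)+\ell\le5\,d(o,p)$. Hence
\[4\omega(o,r)+\kappa r^2\le8\beta^2sr+20r^2W(y,\ell)+\kappa r^2\le29C_2\beta^2h.\]
Since $f(o)\le f(y)$, \eqref{gradient} gives $r|H(o)|\le30C_2\beta^2h$. Then \eqref{taylor} gives
\[f\le f(y)+59C_2\beta^2h\quad\text{on }\bar B(o,r).\]
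Move $o$ towards $a$ by the distance $\min\{r/2,d(o,a)\}$, and call the resulting point $o'$. Then $\bar B(o',r/2)\subset Q(o,r)$.

Consider $x\in Q$ with $d(x,o')\le2\ell$ and $|H(x)|\ge s/32$, and put
\[x^*=\exp_x\big(\exp_x^{-1}o'+\tfrac r4\,g(x)\big).\]
By \eqref{rauch}, $x^*\in\bar B(o',r/2)$. So \eqref{subgrad} and the choice of $\beta$ give
\[|H(x)|\Big(\langle g(x),\exp_x^{-1}o'\rangle+\frac r4\Big)\le f(x^*)-f(x)\le60C_2\beta^2h\le\frac{s}{32}\cdot\frac r8.\]
Thus $\langle g(x),\exp_x^{-1}o'\rangle\le-r/8$. By \eqref{fejer}, a step of length $r/16$ decreases $d(x,o')^2$ by at least $r^2/128$. It therefore decreases $d(x,o')$ by at least $r^2/(512\ell)=2\tau\ell$.

Now $d(x_0,o')\le d(y,o')+\tau\ell<2\ell$. So there is a first $k<1/\tau$ with $|H(x_k)|<s/32$. If $k=0$, then $d(x_k,y)=\tau\ell$. If $k\ge1$, then $d(x_k,o')\le d(y,o')-\tau\ell$, so again $d(x_k,y)\ge\tau\ell$. Finally, $f(x_k)\le f(y)+|H(x_k)|\,d(x_k,y)$ by \eqref{subgrad}.
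\end{proof}

\section{a linearly convergent algorithm}

The algorithm keeps one chord. It lengthens the chord as long as this leads to lower values of $f$. Otherwise it works at smaller and smaller scales until it finds a chord with half the slope.

\begin{algorithm}\label{algo}
Chord algorithm for the Riemannian median.

\noindent\textbf{Step 1:} Put $y=a$ and $s=1$, and choose $z$ with $d(y,z)=\lambda_0$.

\noindent\textbf{Step 2:} Put $\ell=d(y,z)$. Let $x'$ and $x''$ be the best points of the searches on $(y,z,s)$ with radii $2\ell$ and $4\ell$. If $f(x'')\ge f(x')-2\eta s\ell$, go to Step 3. Otherwise do one of the following, and repeat Step 2.
\begin{itemize}
\item \emph{Doubling}, if $\ell<\lambda_0$. Replace $z$ by the point of $[y,x'']$ at distance $2\ell$ from $y$.
\item \emph{Move}, if $\ell=\lambda_0$. Replace $(y,z,s)$ by $(x'',z',8s)$, where $z'\in[x'',y]$ is at distance $\ell$ from $x''$.
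\end{itemize}

\noindent\textbf{Step 3:} Put $y_1=x'$, and let $z_*$ be one of $y,z$ that is farthest from $y_1$. For $j=1,2,\dots$ do the following. Put $\ell_j=2^{-j-1}\ell$, and let $z_j\in[y_j,z_*]$ be at distance $\ell_j$ from $y_j$. On $(y_j,z_j,16s)$, run the search with radius $4\ell_j$ and the probe. If a point $x$ of their outputs satisfies
\begin{equation}\label{test}
d(x,y_j)\ge\tau\ell_j,\qquad f(x)\le f(y_j)+\frac s2\,d(x,y_j),
\end{equation}
replace $(y,z,s)$ by $(y_j,z',s/2)$, where $z'\in[y_j,x]$ is at distance $\tau\ell_j$ from $y_j$, and return to Step 2. Otherwise let $y_{j+1}$ be the best point of the search, and continue.
\end{algorithm}

A \emph{round} is one execution of Step 2, or one iteration of the loop in Step 3. A \emph{pass} consists of all the iterations of one visit to Step 3. Each round works on one triple and makes $O(\Lambda)$ queries. All lengths are of the form $2^{-i}\lambda_0$ with $i$ an integer, so a doubling never gives a length above $\lambda_0$.

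\begin{lemma}\label{invariant}
The algorithm is well defined, the triple of every round is a chord, and the value of $f$ at the anchor never increases. A doubling or a move occurs only if
\begin{equation}\label{drop}
f(x'')<\min_{Q(y,2\ell)}f,\qquad f(x'')<f(y)-2\eta s\ell.
\end{equation}
In Step 3 we have
\begin{equation}\label{stable}
f\ge f(y_j)-32\eta s\ell_j\quad\text{on }Q(y_j,4\ell_j).
\end{equation}
\end{lemma}

\begin{proof}
The first triple is a chord because $f$ is $1$-Lipschitz. Each later anchor is the best point of a search that includes the previous anchor, or is equal to the previous anchor. So the values do not increase. Suppose that $(y,z,s)$ is a chord at the start of Step 2.

If $f(x'')<f(x')-2\eta s\ell$, then \eqref{drop} follows from Proposition \ref{searchprop}. In particular $2\ell<d(y,x'')\le4\ell$. A doubling gives a chord, since $f\le f(y)$ on $[y,x'']$ and \eqref{slope} holds. For a move, \eqref{slope} gives $f(y)-f(x'')\le s\,d(y,x'')$, so $f(z')\le f(x'')+s\ell$ by convexity. It also gives $f\ge f(x'')-5s\ell$ on $Q(x'',\ell)\subset Q(y,5\ell)$. So a move gives a chord too.

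If we go to Step 3, Proposition \ref{searchprop} gives $f\ge f(y_1)-3\eta s\ell$ on $Q(y,4\ell)$. This implies \eqref{stable} for $j=1$. We show by induction that \eqref{stable} holds and that
\begin{equation}\label{drift}
d(y_j,y_1)\le\tau\sum_{i<j}\ell_i\le\ell/4.
\end{equation}
Assume both for $j$. Then $d(y_j,z_*)\ge\ell/4\ge\ell_j$, so $z_j$ exists. Also $d(y_j,y)\le3\ell$, so by \eqref{slope}
\[f(z_*)-f(y_j)\le4s\ell\le16s\,d(y_j,z_*).\]
By convexity and \eqref{stable}, $(y_j,z_j,16s)$ is a chord.

If \eqref{test} holds for some $x$, the new triple is a chord, by convexity on $[y_j,x]$ and by \eqref{stable}, since $32\eta=\tau/2$. If it holds for no $x$, then $d(y_{j+1},y_j)<\tau\ell_j$, because $f(y_{j+1})\le f(y_j)$. This gives \eqref{drift} for $j+1$, and $Q(y_{j+1},4\ell_{j+1})\subset Q(y_j,4\ell_j)$. On the latter set, Proposition \ref{searchprop} gives
\[f\ge f(y_{j+1})-16\eta s\ell_j=f(y_{j+1})-32\eta s\ell_{j+1}.\qedhere\]
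\end{proof}

\begin{lemma}\label{moves}
The algorithm makes at most $CZ\log(2Z)$ moves in all.
\end{lemma}

\begin{proof}
By \eqref{drop} and \eqref{slope}, a move decreases the value at the anchor by at least
\[2\eta s\lambda_0\ge\frac{\eta}{100Z}\,(f(y)-f_*).\]
At the start $f(a)-f_*\le\sigma$. So after $CZ\log(2Z)$ moves all anchors lie in the set $S$ of Proposition \ref{packing}. By \eqref{drop}, after a move away from $y$, every anchor is more than $2\lambda_0$ away from $y$. So at most $1+200Z$ further moves occur.
\end{proof}

For $y\in\B$ let $D(y)$ be the diameter of $\{x\in\B:f(x)\le f(y)\}$. Call iteration $j$ of a pass \emph{localizing} if $D(y_j)\le4\ell_j$. The next lemma says that a long pass is never wasted.

\begin{lemma}\label{window}
In each pass, at most $J=2+\log_2(2C_2\Lambda)$ iterations are not localizing.
\end{lemma}

\begin{proof}
Suppose that iteration $j$ is not localizing and that no point satisfies \eqref{test}. By convexity there is $w\in\B$ with $d(y_j,w)=2\ell_j$ and $f(w)\le f(y_j)$. Apply Proposition \ref{searchprop} to this point and to the chord $(y_j,z_j,16s)$. It gives a point $x$ with $f(x)\le f(y_j)+16\eta s\ell_j$. If $d(x,w)\le\ell_j$, then $d(x,y_j)\ge\ell_j$ and $x$ satisfies \eqref{test}. So we must have
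\[\ell_jW(y_j,\ell_j)\le16C_2s.\]
If also $\kappa\ell_j\le16s$, then Proposition \ref{probeprop} applies, by \eqref{stable} and $2\eta\le\beta^2$. It gives a point satisfying \eqref{test}. So, using \eqref{Wlow},
\[16s<\kappa\ell_j\le2C_2\Lambda\cdot16s.\]
Since $\ell_j$ is halved at each iteration, this holds for at most $J-1$ indices $j$. The test \eqref{test} succeeds at most once in a pass.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Under (A) or (B), for every $\eps\in(0,1/2]$, Algorithm \ref{algo} queries a point $x\in\B$ with $f(x)-f_*\le\eps\sigma$ within its first
\[C\,\Lambda\log(2\Lambda)\Big(Z\log(2Z)+\log\frac1\eps\Big)\]
queries.
\end{theorem}

\begin{proof}
Consider a finite initial sequence of rounds whose anchors all satisfy $f(y)-f_*>\eps\sigma$. It suffices to bound its length by
\begin{equation}\label{rounds}
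C\log(2\Lambda)\big(Z\log(2Z)+\log(1/\eps)\big).
\end{equation}
Let $T$ be the number of moves and $P$ the number of passes completed before the last of these rounds begins. In that round $s=8^T2^{-P}$, and the slope of the chord is $s$ or $16s$. By \eqref{slope}, $\eps\sigma<32\sigma s$. Hence
\begin{equation}\label{passes}
P\le3T+\log_2(32/\eps).
\end{equation}

To count the iterations of Step 3, attach to each round the number $\Gamma$ which is the larger of the length of its chord and the value of $D$ at its anchor. The value of $D$ never increases. The length increases only in a doubling, and then the new length is $2\ell<d(y,x'')\le D(y)$. So $\Gamma$ never increases. Moreover $\eps\sigma<\Gamma\le2\sigma$, since $f$ is $1$-Lipschitz. In a localizing iteration, $\ell_j\le\Gamma\le4\ell_j$. So if a pass contains $k\ge1$ localizing iterations, the value of $\Gamma$ at the last of them is at most $2^{3-k}$ times its value at the first. There are at most $P+1$ passes, and therefore at most $3(P+1)+\log_2(2/\eps)$ localizing iterations. By Lemma \ref{window}, the total number $I$ of iterations of Step 3 satisfies
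\begin{equation}\label{iterations}
I\le(P+1)(J+3)+\log_2(2/\eps).
\end{equation}

A completed pass with $j$ iterations divides the length by $2^{j+1}/\tau$, and a move leaves it unchanged. The length starts at $\lambda_0$ and never exceeds $\lambda_0$. So there are at most $I+P\log_2(2/\tau)$ doublings. Every execution of Step 2 ends with a doubling, a move or the start of a pass. Thus the number of rounds is at most
\[2I+P\log_2(2/\tau)+T+P+2.\]
By Lemma \ref{moves}, \eqref{passes} and \eqref{iterations}, this is bounded by \eqref{rounds}.
\end{proof}

Besides its queries, the algorithm uses only the maps $d$, $\exp$ and $\exp^{-1}$, and it does not need to know $\eps$ or $f_*$. Here are the three model cases.

\begin{corollary}\label{models}
Let $\eps\in(0,1/2]$.

i) For $N$ points of $\R^n$ with arbitrary positive weights, a point with $f(x)\le(1+\eps)f_*$ can be computed deterministically with $O(Nn\log(1/\eps))$ arithmetic operations, comparisons and square roots.

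ii) On the unit sphere of any dimension, if $\mu$ is supported in a closed ball of radius $\sigma\le\pi/4$, then $O(\log(1/\eps))$ queries give $f(x)-f_*\le\eps\sigma$.

iii) On hyperbolic space of curvature $-1$ and of any dimension, if $f(a)\le\sigma/2$, then $O(\sigma\log(2+\sigma)+\log(1/\eps))$ queries give $f(x)-f_*\le\eps\sigma$.
\end{corollary}

\begin{proof}
For i), normalize the weights and let $a$ be the weighted mean. If $m$ is a median, then $f(a)\le f_*+|a-m|\le2f_*$. We may assume that $f(a)>0$. Apply case (B) with $\sigma=2f(a)\le4f_*$ and accuracy $\eps/4$. Here $Z=\Lambda=1$. A query costs $O(Nn)$ operations, and the remaining work is $O(n)$ per query. For ii), apply case (A) with $\rho=2\sigma$, so that $Z=\Lambda=1$. For iii), apply case (B), with $\Lambda=1$ and $Z=\max\{1,\sigma\}$.
\end{proof}

We can also compare directly with the error estimate of \cite{Yang}. Suppose that $\rho<\infty$, that $\rho<\pi/(4\sqrt\Delta)$ if $\Delta>0$, and that $\supp\mu\subset\B$ is not contained in a geodesic. The strong convexity theorem of \cite{Yang} (Theorem 3 of the arXiv version) then implies that the median $m$ is unique, and that $f(x)-f_*\ge\alpha\,d(x,m)^2$ on $\B$ for some $\alpha>0$. Combined with Theorem \ref{main}, this replaces the rate $O(1/k)$ by a geometric one.

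\begin{corollary}
Under these assumptions, the best point $x_k$ among the first $k$ queries of Algorithm \ref{algo} satisfies
\[d(x_k,m)^2\le\frac{2\sigma}{\alpha}\exp\Big(Z\log(2Z)-\frac{k}{C\Lambda\log(2\Lambda)}\Big).\]
\end{corollary}

\section{optimality of the rate and of the radius}

In this section an algorithm is any deterministic rule which chooses each query from the previous answers, and finally returns a point. We follow the adversary method of Nemirovski and Yudin \cite{NY}. The difficulty is to modify $f$ locally while keeping it the mean distance function of a positive measure. This is possible when the distance is essentially a fundamental solution of a power of the Laplacian $\mathcal L$. We write $f_\nu=\int d_p\,\nu(dp)$, and $\delta_p$ for the Dirac mass at $p$.

\begin{theorem}\label{lowerlog}
Let $n$ be odd. There is $c_n>0$ such that the following holds for all sufficiently small $\eps$. An algorithm which returns a point with $f(x)-f_*\le\eps$, for every probability measure supported in the closed unit ball of $\R^n$, makes at least $c_n\log(1/\eps)$ queries for some such measure.
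\end{theorem}

\begin{proof}
Since $n$ is odd, a constant multiple $\mathcal P$ of $\mathcal L^{(n+1)/2}$ satisfies $\mathcal P|x|=\delta_0$. So adding $\mathcal P\phi$ to a measure, where $\phi$ has compact support, adds $\phi$ to $f$ and preserves the total mass.

Let $\mu_0$ be the probability measure on the unit ball with density proportional to $|x|^{1/2-n}$, and put $f_0=f_{\mu_0}$. As $\mathcal P|x|^{3/2}$ is a nonzero multiple of $|x|^{1/2-n}$, elliptic regularity shows that in the open unit ball $f_0$ is the sum of a smooth radial function and of $b|x|^{3/2}$, with $b\ne0$. Since $f_0$ is convex and radial, $b>0$. So there is $r_0\in(0,1/4)$ such that, for $0<|x|\le2r_0$ and $1\le j\le n+2$,
\begin{equation}\label{radial}
f_0(x)-f_0(0)\ge\tfrac b2|x|^{3/2},\qquad|\nabla^jf_0(x)|\le C|x|^{3/2-j}.
\end{equation}

Fix a unit vector $e$ and a smooth function $\chi$ supported in $B(0,1)$ and equal to $1$ on $\bar B(0,1/2)$. For a small $\theta\le1/4$, put $r_k=(\theta/4)^kr_0$, $m_0=0$, and $m_{k+1}=m_k\pm\theta r_ke$ with signs to be chosen. Define
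\[\phi_k(x)=\chi\Big(\frac{x-m_k}{r_k}\Big)\big(f_0(x-m_{k+1})-f_0(x-m_k)\big),\]
and put $f_{k+1}=f_k+\phi_k$ and $\mu_{k+1}=\mu_k+\mathcal P\phi_k$. By induction, $f_k=f_{\mu_k}$, and $f_k=f_0(\cdot-m_k)$ on $B(m_k,r_k)$.

Each $\mu_k$ is a probability measure with a density. Indeed, on $B(m_k,r_k/2)$ the measure $\mu_{k+1}$ is a translate of $\mu_0$. On the annulus $r_k/2\le|x-m_k|\le r_k$, the density of $\mu_k$ is at least $r_k^{1/2-n}/C$, while \eqref{radial} and the mean value theorem give $|\mathcal P\phi_k|\le C\theta r_k^{1/2-n}$. So $\mu_{k+1}\ge0$ if $\theta$ is small enough in terms of $n$. In particular $H=\grad f_k$ for $\mu_k$, and $m_k$ is a median of $\mu_k$.

The two possible balls $\bar B(m_{k+1},r_{k+1})$ are disjoint. We choose the sign so that this ball misses query number $k+1$, and answer with $f_{k+1}$. All later modifications are supported in that ball, so the answer stays valid. Treat the returned point $x$ as one more query. If the algorithm stops after $k$ queries, then $x\notin B(m_{k+1},r_{k+1})$. For the measure $\mu_{k+1}$, convexity and \eqref{radial} give $f(x)-f_*\ge\frac b2r_{k+1}^{3/2}$. This is at most $\eps$ only if $k\ge c_n\log(1/\eps)$.
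\end{proof}

Our last result shows that the radius $\pi/4$ in Corollary \ref{models}\,ii), and hence the bound on $\sigma$ in (A), is the exact threshold for a logarithmic number of queries. On the sphere, the antipode of $x$ is omitted from the integral that defines $H(x)$.

\begin{theorem}\label{lowersphere}
Let $\pi/4<\sigma<\pi/2$ and $\B=\bar B(a,\sigma)\subset\mathbb S^3$. There is $c>0$ such that the following holds for all sufficiently small $\eps$. An algorithm which returns a point with $f(x)-f_*\le\eps$, for every probability measure supported in $\B$, makes at least $c\,\eps^{-1/4}$ queries for some such measure.
\end{theorem}

\begin{proof}
We first construct a measure which has a whole arc of medians and a density bounded below near this arc.

Let $\gamma:[0,2\sigma]\to\B$ be a unit speed diameter of $\B$, with ends $q_1=\gamma(0)$ and $q_2=\gamma(2\sigma)$. Let $G$ be the group of isometries that fix its great circle pointwise. Since $2\sigma>\pi/2$, there are $t_0\in(0,2\sigma)$ and an interior point $p_0$ of $\B$, not on this circle, with $d(\gamma(t_0),p_0)>\pi/2$. Then $(d_{p_0}\circ\gamma)''(t_0)<0$. Take a smooth $G$-invariant density concentrated near the orbit of $p_0$, and add a small smooth $G$-invariant bump at $\gamma(t_0)$. We obtain a measure $\nu$ on $\B$ and a compact interval $I$ around $t_0$ such that the density of $\nu$ is positive on $\gamma(I)$, and $\psi=f_\nu\circ\gamma$ satisfies $\psi''<0$ on $I$. The function $f_\nu$ is smooth on $\mathbb S^3$, being a convolution with a smooth density.

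Let $\nu'$ be the image under $\gamma$ of the measure $\frac12\max\{-\psi'',0\}\,dt$. Then $f_{\nu+\nu'}\circ\gamma$ is convex, and it is affine on $I$, say with slope $b$. For a large number $A$ put
\[\tilde\mu=\nu+\nu'+(A-b/2)\delta_{q_1}+(A+b/2)\delta_{q_2}.\]
Every point of $I$ minimizes $f_{\tilde\mu}\circ\gamma$.

For $x\in\mathbb S^3$ put $E=d_{q_1}(x)+d_{q_2}(x)-2\sigma\ge0$ and $x^*=\gamma(d_{q_1}(x)-E/2)$. The triangle inequality gives $d(x,p)\ge d(x^*,p)+E/2$ for every $p$ on $\gamma$, with equality for $p=q_1,q_2$. Write $x=(x',x'')\in\R^2\times\R^2$, where the great circle is $\{x''=0\}$. A smooth $G$-invariant function is a Lipschitz function of $(x',|x''|^2)$, hence of $x'$, and $x'$ is a linear function of $(\cos d_{q_1},\cos d_{q_2})$. So $f_\nu(x)\ge f_\nu(x^*)-CE$. It follows that
\[f_{\tilde\mu}(x)\ge f_{\tilde\mu}(x^*)+(A-C)E.\]
Take $A\ge C+|b|$, and normalize $\tilde\mu$ to a probability measure $\mu_0$. Then $f_0=f_{\mu_0}$ attains its minimum over $\mathbb S^3$ at every point of $\gamma(I)$.

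On $\mathbb S^3$ we have $\mathcal Ld_x=2\cot d_x$ and $\mathcal L\cot d_x=-4\pi(\delta_x-\delta_{-x})$. So for a smooth function $\chi$,
\[\frac1{8\pi}\int d(x,p)\,\mathcal L^2\chi(p)\,dp=-\chi(x)+\chi(-x).\]
Given $k$, choose disjoint balls $U_1,\dots,U_k\subset\B$ of radius $1/(Ck)$, centered on $\gamma(I)$, in the region where the density of $\nu$ is bounded below. Choose smooth bumps $\chi_j\ge0$ supported in $U_j$, of height $1/(Ck^4)$ at the center. If $C$ is large enough, each
\[\mu_j=\mu_0+\frac1{8\pi}\mathcal L^2\chi_j\,dp\]
is a probability measure on $\B$. Its mean distance function is $f_0(x)-\chi_j(x)+\chi_j(-x)$. So it gives the same answers as $\mu_0$ outside $U_j\cup(-U_j)$. At every point outside $U_j$, this function exceeds its minimum by at least $1/(Ck^4)$.

The $k$ sets $U_j\cup(-U_j)$ are disjoint, since $\sigma<\pi/2$. If the algorithm makes at most $k-2$ queries for $\mu_0$, one of these sets contains neither a query nor the returned point. The algorithm then returns the same point for the corresponding $\mu_j$, and it fails if $1/(Ck^4)>\eps$.
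\end{proof}

\end{document}
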